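\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A sharp threshold for CMC surfaces]{A sharp threshold for constant mean curvature surfaces with controlled topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To each closed oriented Riemannian 3-manifold $\M$ we attach a critical value $H_c\ge0$, the best constant in a linear isoperimetric inequality for spheres. For every $H<H_c$ we construct a stable surface of constant mean curvature $H$, without branch points, whose genus depends only on the topology of $\M$. For almost every $H>H_c$ we construct a branched sphere of constant mean curvature $H$. Unless $\M$ is hyperbolic, all these surfaces have genus at most one, whatever the Heegaard genus. The threshold is sharp for hyperbolic metrics.

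The method works in any codimension. In every closed Riemannian manifold of dimension at least three, almost every multiple of a closed 3-form prescribes the mean curvature of a branched surface whose genus is bounded in terms of the topology.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Let $(\M,g)$ be a closed, connected, oriented Riemannian 3-manifold. We show that the existence problem for constant mean curvature (CMC) surfaces of controlled genus in $\M$ has two regimes. They are separated by the number
\begin{equation}\label{eq:Hc}
H_c=\sup\Big\{H\ge0:\ H\Big|\int_{B^3}f^*\vol\Big|\le \operatorname{Area}(f|_{\partial B^3})\ \text{ for all Lipschitz } f:B^3\to\M\Big\}.
\end{equation}
Put $\gamma(\M)=0$ if $\M$ is not aspherical, and $\gamma(\M)=1$ if $\M$ is aspherical and admits no hyperbolic metric. If $\M$ admits a hyperbolic metric, let $\gamma(\M)$ be the least genus of a quasi-Fuchsian surface subgroup of $\pi_1(\M)$. Such subgroups exist by the theorem of J.~Kahn and V.~Markovic \cite{KM}. The number $\gamma(\M)$ does not depend on $g$.

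\begin{thm}\label{thm:main}
Let $(\M,g)$ be a closed, connected, oriented Riemannian 3-manifold.
\begin{enumerate}
\item For every $H\in[0,H_c)$ there is a stable $H$-CMC immersion, without branch points, of the closed surface of genus $\gamma(\M)$ into $\M$. If $\M$ is aspherical, it is $\pi_1$-injective.
\item For almost every $H>H_c$ there is a branched $H$-CMC sphere in $\M$.
\end{enumerate}
\end{thm}

A branched $H$-CMC surface is a nonconstant, smooth, weakly conformal map $u$ from a closed connected Riemann surface which solves $\tau(u)=H\,u_x\times u_y$ in conformal coordinates. Here $\tau$ is the tension field, so $H$ is the sum of the principal curvatures. Stability refers to the functional $\operatorname{Area}+H\vol$, with no volume constraint.

D.~R.~Cheng and X.~Zhou \cite{CZ1} found branched $H$-CMC spheres for almost every $H$ when $\pi_3(\M)\neq0$. F.~Gaia and X.~Li \cite{GL} then treated all closed oriented 3-manifolds. They obtained, for almost every $H$, a branched surface whose genus is at most the Heegaard genus. Below $H_c$, Theorem \ref{thm:main} removes both the exceptional values of $H$ and the branch points. Above $H_c$, it removes the dependence on the topology. In particular:

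\begin{corollary}
If $\M$ admits no hyperbolic metric, then for every metric and almost every $H>0$ it contains a branched $H$-CMC sphere or an immersed $H$-CMC torus.
\end{corollary}

\begin{rmk}\label{rmk:size}
The following facts are proved in the Appendix. If $\pi_1(\M)$ is infinite, then $H_c$ is at least the Cheeger constant of the universal cover. Thus $H_c>0$ whenever $\pi_1(\M)$ is not amenable. On the other hand, $H_c=0$ for every metric on $S^3$, on $T^3$, or on any torus bundle. A hyperbolic metric has $H_c=2$, no $H$-CMC spheres for $H\le2$, and no $H$-CMC tori for $H<2$. So the threshold in (2) cannot be lowered, and hyperbolic manifolds must be excluded from the corollary. Finally, the surfaces in (1) come from minimizers in homotopy classes, and for $H>H_c$ no such minimizer exists.
\end{rmk}

Our method is not tied to dimension three. Let $\Omega$ be a closed 3-form on a closed Riemannian manifold $\M$, and define $\mathbf H$ by $\langle\mathbf H(v,w),z\rangle=\Omega(z,v,w)$. A \emph{branched $\lambda\Omega$-surface} is a nonconstant, smooth, weakly conformal solution of
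\begin{equation}\label{eq:pde}
\tau(u)=\lambda\,\mathbf H(u_x,u_y)
\end{equation}
on a closed connected Riemann surface. Its mean curvature vector is $\lambda\mathbf H(e_1,e_2)$, where $e_1,e_2$ is an oriented orthonormal tangent frame. Define $\lambda_c$ by \eqref{eq:Hc} with $\Omega$ in place of $\vol$.

\begin{thm}\label{thm:forms}
Let $\M$ be a closed connected Riemannian manifold of dimension $n\ge3$ which has a smooth triangulation with $N_0$ simplices of dimension $n$. Let $\Omega$ be a smooth closed 3-form on $\M$.
\begin{enumerate}
\item For almost every $\lambda>0$ there is a branched $\lambda\Omega$-surface of genus at most $n\,(n+1)!\,N_0$.
\item For almost every $\lambda>\lambda_c$ there is a branched $\lambda\Omega$-sphere.
\end{enumerate}
\end{thm}

For oriented 3-manifolds, the proof of (1) also gives the Heegaard genus as a bound. It therefore recovers the existence theorem of \cite{GL} and extends it to arbitrary prescribing functions (Remark \ref{rmk:heegaard}).

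Theorem \ref{thm:main} says nothing about $H=H_c$. Above $H_c$ we remove neither the null set nor the branch points.

\begin{question}
Is there an unbranched $H$-CMC sphere for almost every $H>H_c$?
\end{question}

\subsection{Related background on minimal and CMC surfaces}
For $H=0$, minimizers in incompressible homotopy classes go back to R.~Schoen and S.-T.~Yau \cite{SY} and to J.~Sacks and K.~Uhlenbeck \cite{SU1,SU2}. Isoperimetric conditions were brought to the Plateau problem for $H$-surfaces by K.~Steffen \cite{St}. A condition on spheres like \eqref{eq:Hc} appears in the work of F.~Duzaar and K.~Steffen \cite{DS}. For closed surfaces of higher genus, one has to show that spheres still control the volume.

X.~Zhou and J.~Zhu \cite{ZZ} constructed almost embedded CMC surfaces for every $H$, without a topological bound on the genus. Working within an isotopy class leads to surfaces that may contain minimal pieces \cite{SS}. In higher codimension, R.~Gao and M.~Zhu \cite{GZ} constructed $\lambda\Omega$-spheres for exact $\Omega$ and almost every $\lambda$ when $\pi_1(\M)$ is finite. They also pose the problem of prescribing the mean curvature vector with control on the genus. For $\Omega=0$, Cheng and Zhou \cite{CZ2} recently obtained branched minimal surfaces in closed manifolds of dimension $4$ and $5$ from multi-parameter families of surfaces.

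The shape of Theorem \ref{thm:main} is modelled on the theory of closed magnetic geodesics. There the Ma\~n\'e critical value separates the energies where compactness always holds from those where a mountain pass works almost everywhere \cite{Co,Me}. In homogeneous 3-manifolds, W.~Meeks, P.~Mira, J.~P\'erez and A.~Ros \cite{MMPR} related the Cheeger constant to a critical mean curvature.

\subsection{Overview of the arguments}
In place of the viscosity method used in \cite{GL}, we use the heat flow, following M.~Struwe \cite{S1,S2}. As in \cite{CM,Zh}, we choose conformal structures for which the Dirichlet energy nearly equals the area. We represent them by metrics of uniformly bounded local geometry. In the absence of bubbles, one elliptic estimate then holds uniformly over moduli space (Lemma \ref{lem:bubble}). It shows that flowing for unit time turns almost optimal maps into almost solutions. No energy identity is needed, since a bubble is already a solution.

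Below $H_c$, we prove that $\operatorname{Area}+H\vol$ is coercive on suitable homotopy classes. For tori this follows from the amenability of $\mathbb Z^2$. A quasi-Fuchsian surface of area $A$ is instead cut along curves of length $O(\sqrt A)$ and reassembled into spheres and tori.

Above $H_c$ there is a sphere of negative energy, hence a mountain pass. Struwe's monotonicity trick \cite{S2} bounds the area, as in \cite{CZ1,GL}. For Theorem \ref{thm:forms}(1) we sweep out $\M$ by an explicit $(n-2)$-parameter family of maps from one fixed surface.

\subsection{Organization of the paper}
Section \ref{sec:prelim} introduces the functional and the metrics on the domain. Section \ref{sec:compact} treats almost solutions and the heat flow. Section \ref{sec:min} proves Theorem \ref{thm:main}(1). Section \ref{sec:minmax} proves Theorem \ref{thm:forms}, whose second part contains Theorem \ref{thm:main}(2).

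\section{Preliminaries}\label{sec:prelim}
Throughout, $\M\subset\R^Q$ is closed, connected and isometrically embedded, $\Omega$ is a closed 3-form, and $0\le\lambda\le\lambda_0$. The surface $\Sigma$ is closed, connected and oriented. Constants may depend on $\M,\Omega,\lambda_0$, the genus, and stated bounds. They never depend on the conformal structure of $\Sigma$.

\subsection{The functional}
Let $A(u)$ be the area of a Lipschitz map $u:\Sigma\to\M$. Given a metric $h$ on $\Sigma$, let $D(u)=\frac12\int|\nabla u|^2$. Then $A\le D$, with equality exactly for weakly conformal maps. For a Lipschitz homotopy $f:[0,1]\times\Sigma\to\M$ set
\[
V(f)=\int_{[0,1]\times\Sigma}f^*\Omega .
\]
This is unchanged by deformations of $f$ which fix its ends. If $u,v$ are uniformly close, the segment between them, projected to $\M$, is a homotopy of mass at most $C\|u-v\|_\infty(D(u)+D(v))$. Hence $V$ extends to paths that are continuous in $C^1$.

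A \emph{family} is a continuous map $F:X\to C^\infty(\Sigma,\M)$, where $X$ is a cube. Let $V(F,x)$ be the volume of $F$ along any path from a fixed corner of $X$ to $x$, and put
\[
E(F,x)=A(F(x))+\lambda V(F,x).
\]

We use the isoperimetric inequality of Federer and Fleming \cite{FF}: an integral $j$-cycle in $\M$ of sufficiently small mass $m$ bounds an integral current of mass at most $Cm^{(j+1)/j}$. In top dimension such a cycle vanishes.

\begin{lemma}\label{lem:valley}
For all sufficiently small $\delta>0$ the following holds. A path $(u_t)_{t\in[0,1]}$ with $A(u_t)\le\delta$ for all $t$ satisfies
\[
\lambda|V|\le\tfrac14\big(A(u_0)+A(u_1)\big).
\]
Consequently, if a family has $\max A(F(\cdot))\ge\delta$ and $A(F(x))\le\delta/5$, then
\begin{equation}\label{eq:valley}
\max E(F,\cdot)\ge E(F,x)+\delta/2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $R_t$ be a filling of the cycle $(u_t)_\#[\Sigma]$ of mass at most $CA(u_t)^{3/2}$. On a short subinterval $[s,t]$, the projected segment and $R_t-R_s$ differ by a 3-cycle of small mass, which is a boundary. Summing over subintervals gives $V=\int_{R_1}\Omega-\int_{R_0}\Omega$, and the first claim follows. For the second, apply it to a path from $x$, stopped when the area first equals $\delta$.
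\end{proof}

Let $e_1,e_2$ be an oriented $h$-orthonormal frame and set
\[
\T(u)=\tau_h(u)-\lambda\mathbf H(du(e_1),du(e_2))=\Delta_hu+B_u(du,du).
\]
Here $B_u$ is a bounded bilinear form depending smoothly on $u$. Along a smooth path of maps,
\begin{equation}\label{eq:firstvar}
\frac{d}{dt}(D+\lambda V)=-\int\langle\T(u),\partial_tu\rangle .
\end{equation}
Since $\Omega$ is alternating, the equation $\T(u)=0$ has an antisymmetric $L^2$ potential. By T.~Rivi\`ere's theorem \cite{Ri}, its $W^{1,2}$ weak solutions are continuous, and hence smooth. In particular, solutions of finite energy extend across punctures. Since $\mathbf H(u_x,u_y)$ is orthogonal to $u_x$ and $u_y$, the Hopf differential of a solution is holomorphic. Thus solutions on $S^2$ are weakly conformal.

\subsection{Metrics on the domain}
\begin{lemma}\label{lem:tame}
Each conformal structure on $\Sigma$ contains a metric $h$, depending continuously on it in $C^\infty$, with the following properties.
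\begin{enumerate}
\item Every point is the centre of a conformal chart, defined on the unit disc, in which $h=e^{2w}|dz|^2$ and $w$ is uniformly bounded in each $C^j$.
\item Outside a bounded number of disjoint conformal cylinders $[a,b]\times S^1$, the surface is covered by a bounded number of unit balls. On these cylinders $h$ is uniformly equivalent to $dt^2+d\theta^2$, and the circles are essential in $\Sigma$. A torus is a single such cylinder, with its ends identified by a rotation.
\item Any sequence of pointed surfaces $(\Sigma,h_i,p_i)$ subconverges smoothly. The limit is conformal to a closed Riemann surface of genus at most that of $\Sigma$, with finitely many points removed. If the cylinders have bounded length, then $\varphi_i^*h_i$ subconverges on $\Sigma$ for suitable orientation-preserving diffeomorphisms $\varphi_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h_0$ be the conformal metric which is hyperbolic, flat of unit area, or round and normalized at three fixed points. It depends continuously on the conformal structure \cite{EE}. Put $r=\min\{1,\operatorname{inj}_{h_0}\}$. On a sphere or torus $r$ is constant, and we take $h=r^{-2}h_0$.

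In the hyperbolic case $\log r$ is $1$-Lipschitz. Indeed, a hyperbolic isometry with translation length $\ell$ moves a point at distance $s$ from its axis by an amount $d$ with $\sinh(d/2)=\sinh(\ell/2)\cosh s$. Let $\log\rho$ be the average of $\log r$ against a fixed smooth radial kernel supported in the unit ball of $\mathbb H^2$. Put $h=\rho^{-2}h_0$. Then $\rho$ is comparable to $r$, and all derivatives of $\log\rho$ are bounded. Charts onto the $h_0$-balls of radius $r(p)/2$ give (1).

For (2), take the standard collars of the closed geodesics of length at most $1$ \cite{Bu}. On a collar, the conformal factor of $h_0$ is comparable to $r$. The complement has bounded area and injectivity radius bounded below. Part (3) is the Deligne--Mumford compactness theorem \cite{Hu}. If $r(p_i)\to0$, the limit is a cylinder.
\end{proof}

We call these metrics \emph{tame}. Summing local inequalities gives, on every tame surface,
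\begin{equation}\label{eq:lady}
\|w\|_{L^4}^2\le C\|w\|_{L^2}\|w\|_{W^{1,2}} .
\end{equation}

Given a family $F$ and $\eps>0$, there are tame metrics $h(x)$, continuous in $x$, such that
\begin{equation}\label{eq:almostconf}
D(F(x))\le A(F(x))+\eps\quad\text{for all }x.
\end{equation}
To see this, fix a metric $h_*$ and use the conformal class of $F(x)^*g+\eta h_*$. The energy of $F(x)$ is at most the area of this metric, which tends to $A(F(x))$ uniformly as $\eta\to0$.

\section{Almost solutions and the heat flow}\label{sec:compact}
All domain metrics in this section are tame, and $\|\cdot\|$ denotes the $L^2$ norm.

\subsection{Asymptotic behavior}
The inequality $|\Delta u|\le|\T(u)|+C|\nabla u|^2$ gives the usual small energy estimate \cite{SU1,DT}. There are $\eps_0,r_0>0$ such that, if $r\le r_0$ and $\int_{B_r}|\nabla u|^2\le\eps_0$, then
\begin{equation}\label{eq:epsreg}
\int_{B_{r/2}}|\nabla^2u|^2+|\nabla u|^4\le C\int_{B_r}|\T(u)|^2+r^{-2}|\nabla u|^2 .
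\end{equation}
A sequence $u_i$ \emph{has a bubble} if, along a subsequence, rescalings of $u_i$ converge weakly in $W^{2,2}_{\rm loc}(\mathbb C)$ to a branched $\lambda\Omega$-sphere. The central estimate is
\begin{equation}\label{eq:key}
\int_\Sigma|\nabla u|^4\le K\big(1+\|\T(u)\|^2\big).
\end{equation}

\begin{lemma}\label{lem:bubble}
Let $u_i:(\Sigma,h_i)\to\M$ be smooth, with $D(u_i)\le\Lambda$. If $u_i$ violates \eqref{eq:key} with constants $K_i\to\infty$, then the sequence has a bubble.
\end{lemma}
\begin{proof}
Let $r_i\le r_0$ be the largest radius such that $\int_B|\nabla u_i|^2\le\eps_0$ on every ball $B$ of radius $r_i$. Summing \eqref{eq:epsreg} over a cover of bounded overlap gives
\[
\int|\nabla u_i|^4\le C\big(\|\T(u_i)\|^2+\Lambda r_i^{-2}\big).
\]
Hence $r_i\to0$ and $r_i\|\T(u_i)\|\to0$. Rescale by $r_i$ about a ball on which the integral equals $\eps_0$. The rescaled maps have $\T\to0$ in $L^2$, and they are bounded in $W^{2,2}_{\rm loc}$ by \eqref{eq:epsreg}. A subsequence converges strongly in $W^{1,4}_{\rm loc}$ to a nonconstant solution on $\mathbb C$ of finite energy. This solution extends to $S^2$ and is weakly conformal.
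\end{proof}

\begin{proposition}\label{prop:limit}
Let $u_i:(\Sigma,h_i)\to\M$ be smooth maps which satisfy \eqref{eq:key} with a fixed $K$. Suppose that
\[
\|\T(u_i)\|\to0,\qquad D(u_i)-A(u_i)\to0,\qquad 0<c\le A(u_i)\le\Lambda .
\]
Then $\M$ contains a branched $\lambda\Omega$-surface of genus at most that of $\Sigma$.
\end{proposition}
\begin{proof}
By \eqref{eq:key}, $\nabla u_i$ is bounded in $L^4$. So \eqref{eq:epsreg} applies at a fixed scale and gives uniform local $W^{2,2}$ bounds.

\smallskip
\noindent\textbf{Step 1.} \emph{Claim: along a subsequence, there are unit balls $B_1(p_i)$ on which the energy of $u_i$ stays bounded away from zero.}

Suppose not. By interpolation with the $L^4$ bound and Morrey's inequality, the oscillation of $u_i$ on unit balls tends to zero uniformly. The energy outside the cylinders of Lemma \ref{lem:tame} also tends to zero.

On a cylinder we use the flat metric. Let $\bar u_i(t)$ be the mean of $u_i$ on $\{t\}\times S^1$. Then $\|u_i-\bar u_i\|_\infty\to0$, and $\|u_i-\bar u_i\|\le C$ by Poincar\'e's inequality on circles. Let $\chi(t)$ be a cut-off function equal to $1$ except within distance $1$ of the ends. On a torus take $\chi=1$. Testing $\Delta u_i$ with $\chi(u_i-\bar u_i)$ gives
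\[
\int\chi|\partial_\theta u_i|^2\le C\|\T(u_i)\|\,\|u_i-\bar u_i\|+C\|u_i-\bar u_i\|_\infty\int|\nabla u_i|^2+o(1)\to0 .
\]
The energy near the ends tends to zero, so $\|\partial_\theta u_i\|\to0$ on the whole cylinder. The area there is at most $\|\partial_tu_i\|\|\partial_\theta u_i\|$. Hence $A(u_i)\to0$, a contradiction.

\smallskip
\noindent\textbf{Step 2.} Pass to a limit of $(\Sigma,h_i,p_i)$. The maps subconverge in $W^{1,4}_{\rm loc}$ to a nonconstant solution of finite energy. It is weakly conformal because $D(u_i)-A(u_i)\to0$, and it extends across the punctures.
\end{proof}

\subsection{The heat flow}
We consider $\partial_tu=\T(u)$ for a fixed metric $h$. This is a semilinear parabolic system of the same form as the harmonic map flow. Smooth initial data have unique maximal smooth solutions, which depend continuously on the data and on $h$. By \eqref{eq:firstvar}, $D+\lambda V$ decreases at the rate $\|\T(u)\|^2$.

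\begin{lemma}\label{lem:flow}
Given $K$, there are $\alpha_0,C>0$ with the following property. Let $u$ solve the flow on $[0,t_*)$, where $t_*\le1$, with
\[
D(u(0))\le\Lambda,\qquad \int_0^{t_*}\|\T(u)\|^2\,dt\le\alpha\le\alpha_0 .
\]
Suppose that \eqref{eq:key} holds at every time at which $D(u)\le\Lambda+1$. Then $D(u)\le\Lambda+1$ throughout, and $u$ extends smoothly beyond $t_*$. If $t_*=1$, then $\|\T(u(1))\|^2\le C\alpha$.
\end{lemma}
\begin{proof}
Write $w=\partial_tu$. As long as $D\le\Lambda+1$,
\[
\Big|\frac{dD}{dt}\Big|\le\|w\|^2+C\|w\|\,\|\nabla u\|_{L^4}^2\le C(\|w\|+\|w\|^2).
\]
So $D$ changes by at most $C(\sqrt\alpha+\alpha)$, which is less than $1$ for small $\alpha_0$. This proves the first claim.

Differentiating the equation gives $|\partial_tw-\Delta w|\le C(|w||\nabla u|^2+|\nabla w||\nabla u|)$. Multiply by $w$ and use \eqref{eq:lady} to obtain
\[
\frac d{dt}\|w\|^2+\|\nabla w\|^2\le C\|\nabla u\|_{L^4}^2\|w\|\big(\|w\|+\|\nabla w\|\big).
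\]
By Young's inequality and \eqref{eq:key}, we get $\frac d{dt}\|w\|^2\le C(1+\|w\|^2)\|w\|^2$. Gronwall's inequality yields
\begin{equation}\label{eq:gronwall}
\|w(t)\|^2\le C\|w(s)\|^2\qquad(0\le s\le t<t_*).
\end{equation}
Thus $w$ stays bounded in $L^2$, so $\nabla u$ stays bounded in $L^4$ and $\Delta u$ in $L^2$. It follows that $\nabla u$ stays bounded in every $L^p$ with $p<\infty$. Parabolic $L^p$ and Schauder estimates now extend the solution. Integrating \eqref{eq:gronwall} in $s$ gives the last claim.
\end{proof}

\section{Minimizers below the critical value}\label{sec:min}
In this section $0<\lambda_c<\infty$.

\subsection{Isoperimetric inequalities in a homotopy class}
\begin{lemma}\label{lem:torus}
If $\Sigma$ is a sphere or a torus and $f$ is a Lipschitz homotopy from $u_0$ to $u$, then
\[
\lambda_c|V(f)|\le A(u_0)+A(u).
\]
\end{lemma}
\begin{proof}
For a sphere, compose $f$ with the map $[0,1]\times B^2\to[0,1]\times S^2$ which collapses $\partial B^2$ to a point. The side of this solid cylinder carries no area, so the definition of $\lambda_c$ gives the claim.

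For the torus $\R^2/\mathbb Z^2$, lift $f$ to $[0,1]\times[0,R]^2$ with $R\in\mathbb N$. We obtain $\lambda_cR^2|V(f)|\le R^2(A(u_0)+A(u))+C_fR$. Divide by $R^2$ and let $R\to\infty$.
\end{proof}

Surface groups of higher genus are not amenable, so this argument does not apply to them. The same constant nevertheless survives to leading order.

\begin{proposition}\label{prop:qf}
Suppose that $\M^3$ admits a hyperbolic metric $g_0$. Let $u_0:\Sigma\to\M$ be a smooth map inducing an isomorphism onto a quasi-Fuchsian subgroup $\Gamma$. Then every Lipschitz homotopy $f$ from $u_0$ to a map $u$ satisfies
\[
\lambda_c|V(f)|\le A(u)+C\sqrt{A(u)}+C,
\]
where $C$ is independent of $f$ and $u$. Areas are measured in the given metric $g$.
\end{proposition}
\begin{proof}
Lift $f$ to $N=\mathbb H^3/\Gamma\cong\Sigma\times\R$. There $\Omega=d\omega$ for a smooth 2-form $\omega$, and $V(f)=\int u^*\omega-\int u_0^*\omega$. By approximation we may assume that $u$ is smooth. The metrics $g$ and $g_0$ are uniformly equivalent on $N$.

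\smallskip
\noindent\textbf{Step 1.} \emph{Claim: the following hold in $N$.}
\begin{enumerate}
\item[(a)] \emph{A null-homotopic loop of length $L$ bounds a disc of area at most $CL$. Two freely homotopic loops of total length $L$ bound an annulus of area at most $CL$.}
\item[(b)] \emph{Every Lipschitz 2-cycle $Z$ satisfies $|\int_Z\omega|\le C\operatorname{Area}(Z)$.}
\item[(c)] \emph{Every Lipschitz map $v$ from a sphere or a torus satisfies $\lambda_c|\int v^*\omega|\le A(v)$.}
\end{enumerate}

Let $\mathcal K\subset\mathbb H^3$ be closed and convex, and let $\pi_s$ be the nearest point projection onto its $s$-neighbourhood. At a point at distance $d>s$ from $\mathcal K$ we have $|d\pi_s|\le\cosh s/\cosh d$. The integral of this bound over $s\in[0,d]$ is at most $1$. Hence the homotopy $(\pi_s)$ sweeps out area at most the length of a curve, and volume at most the area of a surface.

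Taking for $\mathcal K$ a point or the axis of an element of $\Gamma$ gives (a), since homotopies inside a closed geodesic carry no area. For (b), take the convex hull of the limit set. Its quotient is compact, so $\omega$ is bounded there. Moreover $\pi_0$ does not increase $g_0$-area, and $d\omega$ is bounded on $N$. Stokes' theorem gives (b).

For (c), note that $N$ is aspherical and that abelian subgroups of $\Gamma$ are cyclic. So $v$ is homotopic to a map into a point or a closed curve. Now apply Lemma \ref{lem:torus}.

\smallskip
\noindent\textbf{Step 2.} \emph{Claim: there is a finite graph $G\subset\Sigma$ such that $u|_G$ has length at most $C\sqrt{A(u)+1}$ and each component of $\Sigma\setminus G$ lies in an embedded disc or annulus.}

Choose a hyperbolic metric on $\Sigma$ for which $D(u)\le A(u)+1$. Outside the collars of the geodesics of length at most $1$, the injectivity radius exceeds a universal $r_1>0$. This part is covered by a bounded number of discs of radius $r_1/4$ centred in it. By Fubini's theorem and the Cauchy--Schwarz inequality, each of these discs has a concentric circle of radius in $(r_1/4,r_1/2)$ whose image has length at most $C\sqrt{D(u)}$. The admissible radii have positive measure, so we may take the circles in general position. Let $G$ be their union. A component of $\Sigma\setminus G$ either lies inside one of the circles or lies in a collar.

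\smallskip
\noindent\textbf{Step 3.} Each component $P$ of $\Sigma\setminus G$ is a planar surface. Either all of its boundary loops are null-homotopic in $\Sigma$, or exactly two are not, and these two are freely homotopic. Using (a), span the images of the null-homotopic loops by discs, and those of the remaining pair by an annulus. Call the resulting chain $Z_P$.

Then $u|_P$ and $-Z_P$ together form a map $v_P$ from a sphere or a torus. Each edge of $G$ occurs twice, with opposite orientations. Hence $Z=\sum_PZ_P$ is a cycle, and $\sum_P\operatorname{Area}(Z_P)\le C\sqrt{A(u)+1}$. By (b) and (c),
\[
\lambda_c\Big|\int u^*\omega\Big|\le\sum_PA(v_P)+\lambda_c\Big|\int_Z\omega\Big|\le A(u)+C\sqrt{A(u)+1}.\qedhere
\]
\end{proof}

\subsection{Existence and regularity of minimizers}
\begin{definition}
A branched $\lambda\Omega$-surface $u$ is \emph{minimizing} if $A(u)\le A(v)+\lambda V(f)$ for every Lipschitz homotopy $f$ from $u$ to a map $v$.
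\end{definition}

\begin{proposition}\label{prop:min}
Let $0\le\lambda<\lambda_c$. Let $u_0:\Sigma\to\M$ be a smooth map which is a homotopically nontrivial sphere, a $\pi_1$-injective torus, or a surface as in Proposition \ref{prop:qf}. Then there is a minimizing branched $\lambda\Omega$-surface $u$. Either $u$ is a sphere, or it is homotopic to $u_0\circ\varphi$ for a diffeomorphism $\varphi$ of $\Sigma$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:torus} and Proposition \ref{prop:qf}, there is $c>0$ such that
\[
A(u)+\lambda V(f)\ge cA(u)-C
\]
for all homotopies $f$ from $u_0$ to $u$. Let $m$ be the infimum of the left-hand side. For $0<\eps\le1$, let $\mathcal C_\eps$ be the set of triples $(u,f,h)$, with $u$ smooth and $h$ tame, such that $D(u)+\lambda V(f)\le m+\eps$. This set is nonempty by \eqref{eq:almostconf}. On it, $D-A\le\eps$ and $D\le\Lambda$ for a fixed $\Lambda$.

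\smallskip
\noindent\textbf{Case 1.} \emph{There are no $\eps$ and $K$ such that \eqref{eq:key} holds on $\mathcal C_\eps$.}

By Lemma \ref{lem:bubble}, some sequence $(u_i,f_i,h_i)\in\mathcal C_{1/i}$ has a bubble $b$. We claim that $b$ is minimizing. Suppose instead that $f$ is a homotopy from $b$ to $v$ with $A(v)+\lambda V(f)<A(b)$.

Take $R$ large and then $i$ large. On the rescaled disc of radius $R$, the map $u_i$ is close to $b$ in $C^0\cap W^{1,2}$. Its boundary curve is short and close to $b(\infty)$. Replace $u_i$ inside this disc as follows. Send an outer annulus to the geodesic cone from the boundary curve to $b(\infty)$. Map the inner disc by $b$, collapsing its boundary to $\infty$.

This replacement is realized by a homotopy. The changes in area and volume tend to zero as first $i\to\infty$ and then $R\to\infty$. Now run $f$ on the inner disc, inserting an annulus which follows the path $f(\cdot,\infty)$ and carries no area. This lowers $A+\lambda V$ by a fixed amount, contradicting the definition of $m$.

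\smallskip
\noindent\textbf{Case 2.} \emph{The estimate \eqref{eq:key} holds on $\mathcal C_{\eps_1}$ for some $\eps_1$ and $K$.}

Start the heat flow from an element of $\mathcal C_{1/i}$, with $i$ large. The flow stays in $\mathcal C_{1/i}$. Since $D+\lambda V\ge m$, we have $\int\|\T\|^2dt\le1/i$. By Lemma \ref{lem:flow}, the flow exists up to time $1$. It gives $(u_i,f_i,h_i)\in\mathcal C_{1/i}$ with $\|\T(u_i)\|\to0$.

If $\Sigma$ has positive genus, each circle of each cylinder of Lemma \ref{lem:tame} is mapped to a noncontractible loop. Such loops have length bounded below, so the energy bound forces the cylinders to have bounded length. Thus, for every genus, $\varphi_i^*h_i$ subconverges for suitable $\varphi_i$. By \eqref{eq:key} and \eqref{eq:epsreg}, $u_i\circ\varphi_i$ subconverges in $W^{1,4}$, and hence uniformly, to a weakly conformal solution $u$. For large $i$ it is homotopic to $u_0\circ\varphi_i$, so it is nonconstant.

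Let $f$ be a homotopy from $u$ to $v$. Concatenate $f_i$, the projected segment from $u_i$ to $u\circ\varphi_i^{-1}$, and $f$ reparametrized by $\varphi_i^{-1}$. This gives
\[
m\le A(v)+\lambda V(f_i)+\lambda V(f)+o(1)=m-A(u)+A(v)+\lambda V(f)+o(1).
\]
Hence $u$ is minimizing.
\end{proof}

We use two classical facts about branched $H$-CMC surfaces in Riemannian 3-manifolds. First, a surface which minimizes $\operatorname{Area}+H\vol$ with respect to changes on small discs has no true branch points \cite{Gu,MW}. This means that it is locally a branched covering of an embedded disc. Second, a closed surface with this local structure factors as $v\circ\pi$, where $\pi$ is a holomorphic branched covering of closed Riemann surfaces and $v$ is an $H$-CMC immersion \cite{GOR}.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Take $\Omega=\vol$ and $\lambda=H<H_c$. Since $H_c>0$, the group $\pi_1(\M)$ is infinite (Proposition \ref{prop:Hc}).

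If $\M$ is not aspherical, then $\pi_2(\M)\ne0$. Proposition \ref{prop:min} gives a minimizing sphere $u=v\circ\pi$, and $v$ is an immersed sphere. Variations of $v$ lift to variations of $u$, so $v$ is stable.

Suppose that $\M$ is aspherical. By geometrization, either $\pi_1(\M)$ contains $\mathbb Z^2$ or $\M$ is hyperbolic \cite{AFW}. In both cases Proposition \ref{prop:min} applies to a $\pi_1$-injective map $u_0$ of genus $\gamma(\M)$.

The minimizer $u$ is not a sphere. Indeed, a null-homotopy $f$ of a nonconstant sphere $u$ satisfies $H|V(f)|<A(u)$, which contradicts the minimizing property. So $u=v\circ\pi$ is $\pi_1$-injective of genus $\gamma(\M)$, and $\pi$ is $\pi_1$-injective as well. The lift of $\pi$ to the covering associated with its image subgroup is a holomorphic homotopy equivalence. It has degree one, so $\pi$ is unbranched. Hence $u$ is an immersion, and it is stable because it is minimizing.
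\end{proof}

\section{Existence by min-max}\label{sec:minmax}
\subsection{Min-max setup and deformation}
Fix $\delta$ as in Lemma \ref{lem:valley} and a family $F_0$. Let $\mathcal P$ be the set of families homotopic to $F_0$ relative to $\partial X$. On $\partial X$, the function $E(F,\cdot)$ is the same for all $F\in\mathcal P$. Define
\[
w(\lambda)=\inf_{F\in\mathcal P}\max_{x\in X}E(F,x).
\]

\begin{proposition}\label{prop:minmax}
Let $I\subset(0,\lambda_0)$ be an open interval. Suppose that
\begin{enumerate}
\item[(i)] every $F\in\mathcal P$ contains a map of area at least $\delta$;
\item[(ii)] $w(\lambda)>\max_{\partial X}E(F_0,\cdot)$ for all $\lambda\in I$.
\end{enumerate}
Then for almost every $\lambda\in I$ there is a branched $\lambda\Omega$-surface of genus at most that of $\Sigma$.
\end{proposition}
\begin{proof}
The function $m(\mu)=\inf_F\max_x(\mu A+V)$ is nondecreasing, and $w(\lambda)=\lambda m(1/\lambda)$. Fix $\lambda\in I$ such that $m$ is differentiable at $\mu=1/\lambda$, and write $w=w(\lambda)$. We may assume that there is no branched $\lambda\Omega$-sphere.

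\smallskip
\noindent\textbf{Step 1.} \emph{Choice of the family.}

Put $L=m'(\mu)+1$. For small $s>0$ there is $F\in\mathcal P$ with $(\mu+s)A+V\le m(\mu)+Ls$ on $X$. With $\eps=\lambda Ls$, this reads
\[
E(F,x)+\frac{\eps}{L}A(F(x))\le w+\eps .
\]
So $A(F(x))\le4L$ whenever $E(F,x)\ge w-3\eps$.

Choose tame metrics satisfying \eqref{eq:almostconf}, and put $\mathcal E=D+\lambda V$ and $\Lambda=4L+1$. For small $\eps$ we have:
\begin{itemize}
\item $\mathcal E\le w+2\eps$ on $X$;
\item $D\le\Lambda$ wherever $\mathcal E\ge w-2\eps$;
\item $\mathcal E<w-2\eps$ on $\partial X$, by (ii).
\end{itemize}

\smallskip
\noindent\textbf{Step 2.} \emph{The deformation.}

Since there are no spheres, Lemma \ref{lem:bubble} gives a constant $K$, independent of $\eps$, such that \eqref{eq:key} holds for all maps with $D\le\Lambda+1$. Let $u(x,t)$ be the heat flow starting at $F(x)$ with metric $h(x)$, and let $\mathcal E(x,t)$ be its energy. Apply Lemma \ref{lem:flow} with $\alpha=4\eps$. It shows that the flow cannot cease to exist at a time $t\le1$ while $\mathcal E\ge w-2\eps$.

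Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,w-2\eps]$ and to $1$ on $[w-\eps,\infty)$. Solve
\[
\partial_\sigma t(x,\sigma)=\chi\big(\mathcal E(x,t(x,\sigma))\big),\qquad t(x,0)=0,\qquad \sigma\in[0,1].
\]
The solution either stays at $0$ or stays in the part of $[0,1]$ where $\mathcal E(x,\cdot)\ge w-2\eps$. It is therefore defined for all $\sigma$, and it is continuous in $(x,\sigma)$. It vanishes for $x\in\partial X$. Hence $F'(x)=u(x,t(x,1))$ belongs to $\mathcal P$, and $\max E(F',\cdot)\le w+2\eps$.

\smallskip
\noindent\textbf{Step 3.} \emph{Conclusion.}

By the definition of $w$, there is $x$ with $E(F',x)\ge w$. Then $\mathcal E\ge w$ along the flow line from $F(x)$ to $F'(x)$, so $t(x,1)=1$. By Lemma \ref{lem:flow}, the map $u=F'(x)$ satisfies
\[
\|\T(u)\|^2\le C\eps,\qquad D(u)\le\Lambda+1,\qquad D(u)-A(u)\le2\eps .
\]
If $2\eps<\delta/2$, then (i) and \eqref{eq:valley} also give $A(u)>\delta/5$. Let $\eps\to0$ and apply Proposition \ref{prop:limit}.
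\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}(2) and Theorem \ref{thm:main}(2)]
Let $\lambda_c<\lambda_1<\lambda_0$. After a reflection and an approximation, the definition of $\lambda_c$ gives a smooth map $f:B^3\to\M$ with
\[
A(f|_{\partial B^3})+\lambda_1\int_{B^3} f^*\Omega<0 .
\]
Put $F_0(t)(z)=f(tz)$ for $t\in[0,1]$ and $z\in S^2$. For $\lambda\in I=(\lambda_1,\lambda_0)$ we have $E(F_0,0)=0>E(F_0,1)$.

If some $F\in\mathcal P$ had all areas at most $\delta$, Lemma \ref{lem:valley} would give $E(F,1)\ge0$. So (i) holds. Then \eqref{eq:valley} at $t=0$ gives $w(\lambda)\ge\delta/2$, which implies (ii). Apply Proposition \ref{prop:minmax}, and let $\lambda_1\downarrow\lambda_c$ and $\lambda_0\to\infty$ along sequences.
\end{proof}

\subsection{Sweep-outs in any dimension}
The next construction uses coloured triangulations, as in crystallization theory \cite{FGG}.

\begin{proposition}\label{prop:sweep}
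Let $\M^n$ be oriented, $n\ge3$, and let $N=(n+1)!\,N_0$ and $X=[0,2]^{n-2}$. There are a surface $\Sigma$ of genus at most $nN/2$ and a Lipschitz map $\Phi:X\times\Sigma\to\M$ such that:
\begin{enumerate}
\item $x\mapsto\Phi(x)$ is continuous in $C^0\cap W^{1,2}$;
\item $A(\Phi(x))=0$ for $x\in\partial X$;
\item $\int_{X\times\Sigma}\Phi^*\vol=\pm\vol(\M)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The barycentric subdivision has $N$ top simplices. Colour each of its vertices by the dimension of the face of which it is the barycentre. Each top simplex $c$ then has a colour-preserving parametrization $\phi_c:\Delta^n\to\M$, with barycentric coordinates $t_0,\dots,t_n$. Let $c^j$ be the neighbour of $c$ across the facet $\{t_j=0\}$. The maps $\phi_c$ and $\phi_{c^j}$ agree on this facet and have opposite orientation signs.

\smallskip
\noindent\textbf{Step 1.} \emph{A family of triangles.}

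Write points of $X$ as $(x_3,\dots,x_n)$. Define $q:\Delta^2\times[0,1]^{n-2}\to\Delta^n$ by
\[
t_i=y_i\,x_3\cdots x_n\quad(i=0,1,2),\qquad t_j=(1-x_j)\,x_{j+1}\cdots x_n\quad(3\le j\le n).
\]
This is a diffeomorphism between the interiors. It sends $\{y_i=0\}$ into $\{t_i=0\}$ and $\{x_j=1\}$ into $\{t_j=0\}$. It is independent of $y$ when some $x_j=0$.

Choose a smooth function $\beta:[0,2]\to[0,1]$ with $\beta(0)=0$, $\beta'>0$ on $(0,1)$, and $\beta=1$ on $[1,2]$. Put $\bar x=(\beta(x_3),\dots,\beta(x_n))$.

Take one triangle $\Delta^2_c$ for each $c$, oriented by the sign of $\phi_c$. Glue $\Delta_c^2$ to $\Delta^2_{c^i}$ along $\{y_i=0\}$ for $i=0,1,2$. This gives a closed oriented surface $S$, possibly disconnected, with $\chi(S)\ge-N/2$. The maps $\phi_c\circ q(\cdot,\bar x)$ fit together on $S$. When $x_j\ge1$, the triangles of $c$ and $c^j$ coincide with opposite orientations. We now attach handles which allow them to cancel.

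\smallskip
\noindent\textbf{Step 2.} \emph{The handles.}

Let $p_0,p_3,\dots,p_n$ be a smooth partition of unity on $X$, with $p_0$ supported in $\{\max_jx_j<2\}$ and $p_j$ supported in $\{x_j>1\}$. Choose smooth functions $\kappa_j:X\to[0,1]$ equal to $1$ on $\operatorname{supp}p_j$ and to $0$ on $\{x_j\le1\}$.

Cut $\Delta^2$ into triangles $P_0,P_3,\dots,P_n$ by segments from the vertex $e_0$ to the opposite edge. Let $\psi_x:\Delta^2\to\Delta^2$ fix the three vertices and be affine on each $P_j$, sending the base of $P_j$ to a fraction $p_j(x)$ of the opposite edge, in the same order. Then $\psi_x$ maps each edge of $\Delta^2$ to itself.

For each $j\ge3$ and each pair $\{c,c^j\}$, remove the interiors of the two copies of $P_j$. Attach a cylinder $\partial P_j\times[0,2]$ to each copy along $\partial P_j\times\{0\}$, and glue the two cylinders along $\partial P_j\times\{2\}$. The result is a closed, connected, oriented surface $\Sigma$ with $\chi(\Sigma)\ge-N/2-(n-2)N$. Its genus is therefore at most $nN/2$.

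On the copy of $P_0$ belonging to $c$, set $\Phi(x)(y)=\phi_c\,q(\psi_x(y),\bar x)$. On the $j$-th cylinder belonging to $c$, set
\[
\Phi(x)(z,s)=
\begin{cases}
\phi_c\,q\big(e_0+(1-s+s\kappa_j(x))(\psi_x(z)-e_0),\ \bar x\big),&0\le s\le1,\\
\phi_c\,q\big(e_0+\kappa_j(x)(\psi_x(z)-e_0),\ \bar x^{\,s}\big),&1\le s\le2.
\end{cases}
\]
Here $\bar x^{\,s}$ is $\bar x$ with its $j$-th entry replaced by $(2-s)\bar x_j+s-1$. At $s=2$ this entry equals $1$, so the definitions for $c$ and $c^j$ agree. The map $\Phi$ is continuous, and it is smooth on the product of $X$ with each piece of a fixed finite decomposition of $\Sigma$. This gives (1).

\smallskip
\noindent\textbf{Step 3.} \emph{Area and degree.}

The cylinders carry no area. For $s\le1$, either $\kappa_j(x)=1$ and the map is independent of $s$, or $p_j(x)=0$ and it factors through a segment. For $s\ge1$, either $\bar x_j=1$ and the map is independent of $s$, or $\kappa_j(x)=0$ and it is independent of $z$.

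If some $x_j=0$, each copy of $P_0$ is mapped to a point. If some $x_j=2$, then $p_0(x)=0$ and $\psi_x(P_0)$ is a segment. This proves (2).

Only the copies of $P_0$ contribute to (3). On them the Jacobian of $\Phi$ contains the factor $\prod_j\beta'(x_j)$, so it vanishes unless $x\in(0,1)^{n-2}$. For such $x$ we have $\psi_x(P_0)=\Delta^2$. Thus each simplex $c$ is covered once, always with the same sign.
\end{proof}

The following lemma is F.~Almgren's lower bound for widths \cite{Al}. We include his argument.

\begin{lemma}\label{lem:almgren}
Let $\M^n$ be oriented and $\dim X=n-2$. There is $\delta_0>0$ such that every Lipschitz map $G:X\times\Sigma\to\M$ with $A(G(x))\le\delta_0$ on $X$ and $A(G(x))=0$ on $\partial X$ satisfies $\int G^*\vol=0$.
\end{lemma}
\begin{proof}
Triangulate $X$ so finely that $a(\sigma)=G_\#[\sigma\times\Sigma]$ has mass at most $\delta_0$ for every simplex $\sigma$. Then $\partial a(\sigma)=a(\partial\sigma)$, and $a(\sigma)=0$ for $\sigma\subset\partial X$.

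By induction on the dimension, the isoperimetric inequality gives currents $b(\sigma)$ of mass at most $C\delta_0$ with $\partial b(\sigma)=a(\sigma)-b(\partial\sigma)$. We take $b(\sigma)=0$ for $\sigma\subset\partial X$. When $\dim\sigma=n-2$, the cycle $a(\sigma)-b(\partial\sigma)$ has dimension $n$ and small mass, so it vanishes. Summing over these simplices gives $a(X)=b(\partial X)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}(1)]
Passing to the orientation cover at most doubles $N_0$, so we may assume that $\M$ is oriented. Fix $\lambda_0$, and take $\delta<\delta_0$ as in Lemma \ref{lem:valley}. Let $F_0$ be obtained by mollifying $\Phi$ and projecting to $\M$. By Proposition \ref{prop:sweep}(1) and (2), we can arrange that, for $x\in\partial X$, all maps on the projected segment from $\Phi(x)$ to $F_0(x)$ have area at most $\delta/5$.

Suppose that some $F\in\mathcal P$ has all areas less than $\delta$. Smooth $F$ in $x$, keeping its boundary values, and attach the projected segments as a collar along $\partial X$. The resulting map $G$ has the boundary values of $\Phi$ and is homotopic to $\Phi$ relative to them. So $\int G^*\vol\ne0$, contradicting Lemma \ref{lem:almgren}. This proves (i).

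Applying \eqref{eq:valley} at the points of $\partial X$ gives (ii) on $I=(0,\lambda_0)$. The theorem follows from Proposition \ref{prop:minmax}, since $\lambda_0$ is arbitrary and $\Sigma$ does not depend on it.
\end{proof}

\begin{rmk}\label{rmk:heegaard}
The proof uses only properties (1)--(3) of $\Phi$. For $n=3$, a Heegaard splitting provides such a map, with $\Sigma$ the Heegaard surface. Hence, for every smooth function $k$ on a closed oriented 3-manifold and almost every $\lambda>0$, there is a branched surface of mean curvature $\lambda k$ whose genus is at most the Heegaard genus.
\end{rmk}

\appendix
\section{Properties of the critical value}
\begin{proposition}\label{prop:Hc}
Let $\M$ be a closed oriented Riemannian 3-manifold. Then $H_c<\infty$, and the following hold.
\begin{enumerate}
\item If $\pi_1(\M)$ is finite, or $\M$ is a torus bundle, then $H_c=0$.
\item If $\pi_1(\M)$ is infinite, then $H_c$ is at least the Cheeger constant $\operatorname{Ch}(\widetilde\M)$.
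\item A hyperbolic metric has $H_c=2$. It admits no branched $H$-CMC sphere for $0\le H\le2$, and no branched $H$-CMC torus for $0\le H<2$.
\item If $H>H_c$, no branched $H$-CMC surface is minimizing.
\end{enumerate}
\end{proposition}
\begin{proof}
Testing \eqref{eq:Hc} on a geodesic ball gives $H_c<\infty$.

(1) If $\pi_1(\M)$ is finite, there is a map $S^3\to\M$ of nonzero degree. It gives a ball with nonzero volume and constant boundary values. In a torus bundle, move a fibre $j$ times around the base. This homotopy has volume $\pm j\vol(\M)$, while the areas of its ends are independent of $j$. By Lemma \ref{lem:torus}, $H_c$ cannot be positive.

(2) Lift $f:B^3\to\M$ to $\widetilde\M$. Its local degree is an integer-valued $BV$ function of compact support, with total variation at most $A(f|_{\partial B^3})$. The coarea formula gives $\operatorname{Ch}(\widetilde\M)\,|\int f^*\vol|\le A(f|_{\partial B^3})$. By R.~Brooks' theorem \c{}\cite{Br}, this constant is positive when $\pi_1(\M)$ is not amenable.

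(3) We have $\operatorname{Ch}(\mathbb H^3)=2$, and the ratio of area to volume for large geodesic balls tends to $2$. The Gauss curvature of an $H$-CMC surface is at most $-1+H^2/4$. Its integral is at least $2\pi\chi(\Sigma)$, by the Gauss--Bonnet formula with branch points.

(4) There is a ball $f$ with $A(f|_{\partial B^3})+H\int f^*\vol<0$. At arbitrarily small cost, make the given surface constant on a small disc. Move the centre of this disc along a path to $f(0)$, which creates no area. Then expand it through the spheres $f(t\,\cdot)$. This lowers $A+HV$.
\end{proof}

\end{document}
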